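\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Justification of the Craik--Leibovich approximation]{Justification of the Craik--Leibovich approximation for three-dimensional gravity water waves with vorticity}
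\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Euler equations with gravity and a free surface over a flat bottom, for horizontally periodic flows without surface tension. Formal asymptotics predict that a current of size $\eps^2$ below waves of size $\eps$ obeys the Craik--Leibovich equation on the time scale $\eps^{-2}$. We prove this for general wave fields and currents, on every time interval on which the limit system has a regular solution. The limit system includes the feedback of the current on the waves. We also show that data of size $\eps$ with arbitrary vorticity of size $\delta$ have a lifespan of order at least $(\eps^2+\delta)^{-1}$. The proofs rest on energies which contain normal-form corrections, both on the surface and inside the fluid.
\end{abstract}
\maketitle

\section{Introduction and Results}

The Craik--Leibovich (CL) equation \cite{CL76} is the standard model for the action of surface waves on ocean currents and the basis of the theory of Langmuir circulation. Here we deduce it from the free-surface Euler equations
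\begin{equation}\label{euler}
\begin{aligned}
&\partial_tv+v\cdot\nabla v+\nabla p=-e_3,\quad \dv v=0 &&\text{in } \mathcal D_t=\{x\in\T^2,\ -h<z<\eta(x,t)\},\\
&p=0,\quad \partial_t\eta=v\cdot n &&\text{on } z=\eta,\\
&v_3=0&&\text{on } z=-h.
\end{aligned}
\end{equation}
Here $\T^2=(\R/2\pi\mathbb Z)^2$, the depth $h>0$ is fixed, and $n=(-\nabla\eta,1)$. We write $\Omega=\curl v$ and $v_h=(v_1,v_2)$. Data are called \emph{admissible} if they are $C^\infty$, satisfy $\dv v=0$ and the bottom condition, and
\begin{equation}\label{norm}
\int_{\T^2}\eta=0,\qquad \int_{\mathcal D_t}v_h=0 .
\end{equation}
These two conditions are preserved in time and only fix the frame of reference.

Let $S=\T^2\times(-h,0)$. We identify functions on $\mathcal D_t$ with functions on $S$ by means of
\[
\Theta(x,z)=(x,z+\sigma),\qquad \sigma=\chi(z)e^{z|D|}\eta,
\]
where $\chi$ is smooth, $\chi(0)=1$, and $\chi=0$ for $z\le -h/2$. The state $\UU=(\eta,v)$ then lies in $\mathbb H^s=H^s(\T^2)\times H^s(S)^3$. All Sobolev norms of order $r$ are denoted by $\|\cdot\|_r$.

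Let $\omega$ be the Fourier multiplier with symbol $\omega(k)=\omega_{|k|}$, where $\omega_r=\sqrt{r\tanh(hr)}$. For complex functions $Z$ on $\T^2$ with mean zero we set
\[
\WW Z=\big(\re Z,\ \nabla\HH_0\,\omega^{-1}\im Z\big),\qquad \HH_0=\frac{\cosh((z+h)|D|)}{\cosh(h|D|)} .
\]
The linear irrotational waves are $\WW e^{-it\omega}Z$. The CL regime is described by the ansatz
\[
\UU\approx\eps\,\WW e^{-it\omega}A(T),\qquad \Omega\approx\eps^2\curl w(T),\qquad T=\eps^2t .
\]
Let $P_r$ be the projection onto the wave vectors of length $r>0$. The Stokes drift of the waves is
\begin{equation}\label{drift}
v^S=\sum_r\frac1{2\omega_r^3}\im\big((\nabla\overline{\Phi_r}\cdot\nabla)\nabla\Phi_r\big),\qquad \Phi_r=\HH_0P_rA ,
\end{equation}
and the limit system reads
\begin{align}
&\partial_T\curl w=\curl\big((w+v^S)\times\curl w\big)\quad\text{in }S,\label{CL}\\
&\dv w=0,\qquad w_3|_{\partial S}=0,\qquad \int_S(w+v^S)_h=0,\label{con}\\
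&\partial_TA=\mathcal C(A)+\sum_r\frac1{2\omega_r^2}P_rJ_wP_rA .\label{amp}
\end{align}
Equation \eqref{CL} is the curl of the CL equation $\partial_Tw+w\cdot\nabla w+\nabla\pi=v^S\times\curl w$. In \eqref{amp}, $\mathcal C$ is Zakharov's resonant four-wave term \cite{Za68}, which is defined in \eqref{Cdef}. The operator $J_w$ is given by
\[
\int_{\T^2}(J_wf)\,g=\int_Sw\cdot[\nabla\HH_0f,\nabla\HH_0g],\qquad [X,Y]=X\cdot\nabla Y-Y\cdot\nabla X .
\]
An \emph{$H^s$ solution} of \eqref{CL}--\eqref{amp} is a solution which is bounded in $H^s\times H^s$ and continuous in $L^2\times L^2$, with $A$ of mean zero. Our main result is the following.

\begin{theorem}\label{main}
Let $s\ge20$ be an integer and let $(A,w)$ be an $H^s$ solution on $[0,T_0]$. Let $\UU^\eps(0)$ be admissible data such that, as $\eps\to0$,
\begin{align*}
\|\UU^\eps(0)\|_s&=\OO(\eps),& \|\UU^\eps(0)-\eps\WW A(0)\|_0&=o(\eps),\\
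\|\Omega^\eps(0)\|_{s-1}&=\OO(\eps^2),& \|\Omega^\eps(0)-\eps^2\curl w(0)\|_0&=o(\eps^2).
\end{align*}
Then for small $\eps$ the solution of \eqref{euler} exists and is smooth on $[0,T_0/\eps^2]$, and
\begin{equation}\label{conv}
\sup_{t\in[0,T_0/\eps^2]}\Big(\big\|\eps^{-1}\UU^\eps(t)-\WW e^{-it\omega}A(\eps^2t)\big\|_{s-1}
+\big\|\eps^{-2}\Omega^\eps(t)-\curl w(\eps^2t)\big\|_{s-2}\Big)\to0 .
\end{equation}
For all initial values $(A(0),w(0))\in H^s\times H^s$ with $\int A(0)=0$ and \eqref{con}, such data exist, and there is a unique $H^s$ solution on some interval $[0,T_0]$.
\end{theorem}

The waves need not be monochromatic, no separation of spatial scales is assumed, and the vorticity need not vanish at the surface. There is no smallness condition on $A$, $w$ or $T_0$. We do not claim a rate of convergence, and we have not optimized $s$. The same estimates give a lifespan bound for every size of the vorticity.

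\begin{theorem}\label{life}
For every integer $s\ge20$ there are $c,C,\eps_0>0$ with the following property. If $0<\delta\le\eps\le\eps_0$ and the data are admissible with $\|\UU(0)\|_s\le\eps$ and $\|\Omega(0)\|_{s-1}\le\delta$, then the solution of \eqref{euler} is smooth for $0\le t\le c/(\eps^2+\delta)$, and on this interval
\[
\|\UU(t)\|_s\le C\eps,\qquad\|\Omega(t)\|_{s-1}\le C\delta .
\]
\end{theorem}

The time $1/\delta$ is the turnover time of the vorticity. The time $\eps^{-2}$ cannot be improved in the bound for $\Omega$, see Remark \ref{sharp}.

\medskip

The CL equation has been derived formally by multiple scales \cite{CL76}, by Lagrangian averaging \cite{AM78,Le80}, and in a geometric framework \cite{Ya16}. Models with feedback on the waves were recently proposed by Vanneste and Young \cite{VY26} and, without separation of spatial scales, by Onuki and Fujiwara \cite{OF26} and Gallet \cite{Ga26}. System \eqref{CL}--\eqref{amp} is of the latter type, so the idea of the coupled model is not new. We are not aware of an earlier proof that three-dimensional gravity waves follow such a model, or even that they exist long enough to do so.

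For general vorticity, the local theory \cite{ChL00,WZZZ,IPTT} gives times of order $\eps^{-1}$. Times of order $\eps^{-2}$ are known for irrotational periodic waves, see \cite{Zh22} for deep water in three dimensions. They are also known in two dimensions for constant vorticity \cite{IT19} and for point vortices \cite{Su20}. The closest result is due to Ginsberg and Pusateri \cite{GP24}, following \cite{Gi18}. They treat deep water over $\R^2$, with data in weighted spaces and vorticity vanishing on the surface, and reach times $\delta^{-1+\kappa}$ for every $\kappa>0$. For $\delta=\eps^2$ this falls short of the CL time scale. For much smaller $\delta$ it exceeds $\eps^{-2}$ thanks to dispersive decay, which is absent for the persistent wave fields considered here.

To pass from $\eps^{-1}$ to $\eps^{-2}$ one must remove three effects of order $\eps$: the quadratic interaction of the waves, the transport of vorticity by the waves, and vortex stretching by the waves. None of them is resonant, but normal-form transforms in the sense of \cite{Sh85} lose derivatives. We use the idea by which D\"ull \cite{Du17} justified the NLS approximation for a quasilinear Klein--Gordon equation, and which goes back to Hunter, Ifrim, Tataru and Wong \cite{HITW}. The normal form is used only to add a cubic term to the energy, and a further quartic term cancels the remaining loss of derivatives.

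We apply this idea twice. On the surface we work with the pressure gradient, as in \cite{ChL00,IPTT}, because in this variable the vorticity causes no loss of regularity. We do not compute the cubic correction. Its symbol estimates follow from homogeneity and from the ordinary energy estimate. Inside the fluid we correct the energy of the vorticity with the displacement field of the waves. A normal form for the stretching term already appears in \cite{GP24}. Both estimates are linear in the highest energies, which allows us to reach the end of the given interval $[0,T_0]$. The limit is then identified by filtering and compactness in the spirit of \cite{Sc94}.

We use the following local theory \cite[Theorems 1.1 and 1.3]{WZZZ}. Smooth data for which $h+\eta$ and $-\partial_zp|_{z=\eta}$ have positive lower bounds generate a unique smooth solution. It can be continued as long as such lower bounds persist and the curvature of the surface and the Lipschitz norm of $v$ remain bounded. These theorems are written there for $x\in\R^2$; we use their periodic version, whose proof is the same.

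\medskip

Section \ref{sec2} derives the limit system and shows that uniformly bounded families of solutions converge to it. Section \ref{sec3} constructs the energies and completes the proofs of both theorems.

\medskip
{\bf Notation.} We write $\la f,g\ra=\re\int_{\T^2}f\cdot\bar g$ and $\la\xi\ra=(1+|\xi|^2)^{1/2}$. By $\HH f$ we denote the harmonic function in $\mathcal D_t$ with surface value $f$ and zero normal derivative at the bottom. The Dirichlet--Neumann operator is $Gf=G(\eta)f=n\cdot\nabla\HH f|_{z=\eta}$. It is symmetric, and $G_0=G(0)=\omega^2$. Negative powers of $\omega$, $G_0$ and $\Delta$ annihilate constants. The material derivative is $D_t$. On the surface it equals $\partial_t+V\cdot\nabla$, where $V=v_h|_{z=\eta}$. Throughout,
\[
m=\|\UU\|_{s-1},\quad M=\|\UU\|_s,\quad \nu=\|\Omega\|_{s-2},\quad N=\|\Omega\|_{s-1},\quad d=m^2+\nu,\quad d^*=mM+N .
\]
We assume $M\le\eps_1$ with a small $\eps_1=\eps_1(s,h)$, so that $d\lesssim m$ and $d^*\lesssim M$.

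\section{The Derivation of the Craik--Leibovich Approximation}\label{sec2}

We first fix a way of handling expansions in $\UU$. For $0<\lambda\le1$ let $\|f\|_{r,\lambda}=\|f\|_{r-1}+\lambda\|f\|_r$. We write $F\in\TT^r_j$ if $F(\UU)=\sum_{i\ge j}F_i(\UU,\dots,\UU)$, where the $i$-linear maps $F_i$ have norm at most $C^{i+1}$ from $\|\cdot\|_{s,\lambda}$ to $\|\cdot\|_{r,\lambda}$, uniformly in $\lambda$. The choices $\lambda=m/M$ and $\lambda=\min_l\|\UU_l\|_{s-1}/\|\UU_l\|_s$ give, for $j\ge1$,
\begin{equation}\label{tame}
\begin{gathered}
\|F(\UU)\|_{r-1}\lesssim m^j,\qquad\|F(\UU)\|_r\lesssim m^{j-1}M,\\
\|F_j(\UU_1,\dots,\UU_j)\|_r\lesssim\max_i\|\UU_i\|_s\prod_{l\ne i}\|\UU_l\|_{s-1}.
\end{gathered}
\end{equation}
By Moser's inequality, multiplication $H^\rho\times H^r\to H^r$ is bounded uniformly in $\lambda$ if $r\ge1$ and $\rho\ge\max(r,5)$. Hence these classes obey the usual Sobolev rules for products, derivatives and traces.

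In the coordinates of $S$ the physical gradient is $\nabla-(1+\partial_z\sigma)^{-1}\nabla\sigma\,\partial_z$, and $\sigma\in\TT_1^{s+1/2}$. Derivatives with respect to the coordinates of $S$ will be called flat. Consider the Poisson problem in $\mathcal D_t$ with Dirichlet data on top and Neumann data at the bottom. It is solved by a Neumann series around the flat problem. This series maps data in $H^{r-2}\times H^{r-1/2}\times H^{r-3/2}$ to $H^r$ for $2\le r\le s+\frac12$, uniformly in $\lambda$ if $r\ge3$. In particular, $G(\eta):H^r\to H^{r-1}$ has a power series which is uniform in $\lambda$ for $\frac52\le r\le s$. We will also use the flat div-curl estimate, for integers $r\ge1$,
\begin{equation}\label{dc}
\|f\|_r\lesssim\|\dv f\|_{r-1}+\|\curl f\|_{r-1}+\|f_3|_{\partial S}\|_{r-1/2}+\Big|\int_Sf_h\Big| .
\end{equation}

\begin{lemma}\label{lin}
Let $\UU$ be admissible and $Z_0=\eta+i\omega^{-1}(v_3|_{z=\eta})$. Then
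\[
\|\UU-\WW Z_0\|_{s-1}\lesssim d,\qquad\|\UU-\WW Z_0\|_s\lesssim d^* .
\]
\end{lemma}
{\bf Proof.} We have $\UU-\WW Z_0=(0,f)$ with $f=v-\nabla\HH_0G_0^{-1}(v_3|_{z=\eta})$. The flat divergence of $f$, and the difference between its flat curl and $\Omega$, belong to $\TT_2^{s-1}$. The component $f_3$ vanishes at the bottom. On top it is constant, and the constant is a multiple of $\int_S\dv f$. By \eqref{norm}, $\int_Sf_h=-\int_Sv_h\,\partial_z\sigma$. Now apply \eqref{dc} and \eqref{tame}.\qed

\medskip
Next we separate waves and current. Let $\psi$ be the solution with mean zero of $G\psi=v\cdot n$, and set
\[
\Phi=\HH\psi,\qquad\tilde w=v-\nabla\Phi,\qquad W=\frac{G\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2}=\partial_z\Phi|_{z=\eta}.
\]
The field $\tilde w$ is divergence-free and tangent to $\partial\mathcal D_t$.

\begin{lemma}\label{bern}
Smooth solutions of \eqref{euler} satisfy
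\begin{equation}\label{zcs}
\partial_t\eta=G\psi,\qquad\partial_t\psi=-\eta-\tfrac12|\nabla\psi|^2+\tfrac12(1+|\nabla\eta|^2)W^2+\mathcal J,
\end{equation}
where, for all smooth $g$,
\begin{equation}\label{J}
\int_{\T^2}\mathcal J\,Gg=\int_{\mathcal D_t}\tilde w\cdot[\nabla\Phi,\nabla\HH g]-\int_{\mathcal D_t}\Omega\cdot(\tilde w\times\nabla\HH g)-\frac12\int_{\T^2}|\tilde w|^2\,Gg .
\end{equation}
Integrands over $\T^2$ are evaluated on the surface.
\end{lemma}
{\bf Proof.} Let $\Pi=\partial_t\Phi+\frac12|v|^2+p+z$. The chain rule gives \eqref{zcs} with $\mathcal J=\Pi-\tilde w\cdot\nabla\Phi-\frac12|\tilde w|^2$. The Euler equation says that $\nabla\Pi=-\partial_t\tilde w-\Omega\times v$.

Fix $t$, extend $\HH g$ smoothly across the surface, and let $Y$ be its gradient. Since $\int_{\mathcal D_{t'}}\tilde w(t')\cdot Y=0$ for all $t'$, we have $\int_{\mathcal D_t}\partial_t\tilde w\cdot Y=-\int_{\T^2}G\psi\;\tilde w\cdot Y$. Hence
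\[
\int_{\T^2}\Pi\,Gg=\int_{\mathcal D_t}\nabla\Pi\cdot Y=\int_{\T^2}G\psi\;\tilde w\cdot Y-\int_{\mathcal D_t}\Omega\cdot(v\times Y).
\]
Because $\Omega=\curl\tilde w$ and $\curl(\nabla\Phi\times Y)=-[\nabla\Phi,Y]$, integration by parts gives
\[
\int_{\mathcal D_t}\Omega\cdot(\nabla\Phi\times Y)=-\int_{\mathcal D_t}\tilde w\cdot[\nabla\Phi,Y]+\int_{\T^2}\big(G\psi\;\tilde w\cdot Y-Gg\;\tilde w\cdot\nabla\Phi\big).
\]
Together these identities yield \eqref{J}.\qed

\medskip
For $\mathcal J=0$, \eqref{zcs} is the Hamiltonian system of \cite{Za68,CS93}. We recall from \cite{La05} the formula
\begin{equation}\label{shape}
dG(\eta)[\dot\eta]\psi=-G(\dot\eta W)-\dv\big(\dot\eta(\nabla\psi-W\nabla\eta)\big).
\end{equation}
It shows that each Taylor coefficient of $G$ is a finite expression in products, derivatives and $G_0$. For $Z=\eta+i\omega\psi$ we obtain
\begin{equation}\label{Zeq}
\partial_tZ=-i\omega Z+Q_2(Z)+Q_3(Z)+\dots+i\omega\mathcal J .
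\end{equation}
Here $Q_j$ is a translation-invariant Hamiltonian vector field of degree $j$ in $(Z,\bar Z)$. Its Fourier coefficients grow at most like the $(j+1)$-st power of the largest wave number involved.

The function $r\mapsto\omega_r$ is increasing. It is concave, being the geometric mean of two concave functions, and $\omega_r/r$ is strictly decreasing. It is therefore strictly subadditive, and
\begin{equation}\label{nonres}
|\omega(\xi_1)\pm\omega(\xi_2)\pm\omega(\xi_3)|\ge2\omega_1-\omega_2>0\qquad\text{if }\ \xi_1+\xi_2+\xi_3=0,\ \ \xi_j\in\mathbb Z^2\setminus\{0\}.
\end{equation}
For a vector field $F$ let $F^\tau(A)=e^{i\tau\omega}F(e^{-i\tau\omega}A)$. By \eqref{nonres} we may divide each monomial of the cubic Hamiltonian by its phase. This produces a quadratic Hamiltonian vector field $\BB$ with $\partial_\tau\BB^\tau=-Q_2^\tau$. We define
\begin{equation}\label{Cdef}
\mathcal C(A)=\lim_{L\to\infty}\frac1L\int_0^L\big(Q_3+(d\BB)Q_2\big)^\tau(A)\,d\tau .
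\end{equation}

\begin{lemma}\label{uniq}
The limit system has the following properties.\\[1mm]
{\bf a)} We have
\[
\widehat{\mathcal C(A)}(\xi_4)=-i\omega(\xi_4)\sum\mathsf T_{1234}\,\hat A(\xi_1)\hat A(\xi_2)\overline{\hat A(\xi_3)},
\]
where the sum runs over $\xi_1+\xi_2=\xi_3+\xi_4$ with $\omega(\xi_1)+\omega(\xi_2)=\omega(\xi_3)+\omega(\xi_4)$. The coefficients satisfy $\mathsf T_{1234}=\mathsf T_{2134}=\overline{\mathsf T_{3412}}$ and $|\mathsf T_{1234}|\lesssim\max_j|\xi_j|^6$.\\[1mm]
{\bf b)} The Stokes drift satisfies $\dv v^S=0$, $v^S_3=0$, and $\int_Sv^S_h=\frac12\im\int_{\T^2}\bar A\,\omega^{-1}\nabla A$.\\[1mm]
{\bf c)} An $H^s$ solution is determined by $A(0)$ and $\curl w(0)$.
\end{lemma}
{\bf Proof.} a) The field $((d\BB)Q_2+(dQ_2)\BB)^\tau=-\partial_\tau((d\BB)\BB)^\tau$ has mean zero in $\tau$. Thus $(d\BB)Q_2$ may be replaced in \eqref{Cdef} by the Lie bracket $\frac12((d\BB)Q_2-(dQ_2)\BB)$, which is Hamiltonian. Hence $\mathcal C=-2i\omega\,\delta H/\delta\bar A$ for a real quartic $H$ consisting of resonant monomials. By strict subadditivity, each of them has two factors $\hat A$ and two conjugate factors. The bound follows from the bounds for $Q_2$ and $Q_3$.

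b) The field $v^S$ is a combination of the Lie brackets $[\nabla\overline{\Phi_r},\nabla\Phi_r]$ of divergence-free fields. Since $\Phi_r$ is a real function of $z$ times $P_rA$, the product $\nabla\overline{\Phi_r}\cdot\nabla\partial_z\Phi_r$ is real. The last claim is Green's formula $\int_S\nabla\overline{\Phi_r}\cdot\nabla\partial_j\Phi_r=\omega_r^2\int\overline{P_rA}\,\partial_jP_rA$ for $j=1,2$.

c) For two solutions let $\alpha=A-A'$ and $e^2=\|\omega^{-1/2}\alpha\|_0^2+\|\curl(w-w')\|_0^2$. In \eqref{drift} only wave vectors of equal length interact, so all derivatives can be put on $A$ or $A'$. Hence $\|v^S-v'^S\|_1\lesssim e$, and $\|w-w'\|_1\lesssim e$ by \eqref{dc}. By b), the $L^2$ estimate for the difference of the equations \eqref{CL} contributes $\OO(e^2)$ to $\partial_Te^2$.

The operator $P_rJ_wP_r$ is skew-adjoint and commutes with $\omega$, and $P_rJ_{w-w'}P_r$ has norm $\OO(r^4e)$ on $L^2$. So the last term in \eqref{amp} also contributes $\OO(e^2)$.

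Finally, $\mathcal C(A)-\mathcal C(A')$ is an average of $d\mathcal C(A'')\alpha$ over the segment joining $A'$ to $A$. With subscripts denoting Fourier coefficients at $\xi_j$, the quantity $\la\omega^{-1}d\mathcal C(A'')\alpha,\alpha\ra$ is a constant times the imaginary part of
\[
2\sum\mathsf T_{1234}\,\alpha_1A''_2\overline{A''_3}\,\bar\alpha_4+\sum\mathsf T_{1234}\,A''_1A''_2\,\bar\alpha_3\bar\alpha_4 .
\]
The first sum is real by a). In the second sum the resonance condition forces $|\xi_3|+|\xi_4|\lesssim|\xi_1|+|\xi_2|$, so this sum is $\OO(\|A''\|_8^2\,e^2)$. Gronwall's inequality completes the proof.\qed

\begin{lemma}\label{comp}
Let $\eps\to0$ along a sequence and let $T^\eps\to T^*$. Let $\UU^\eps$ be solutions on $[0,T^\eps/\eps^2]$ with admissible data and with $M\lesssim\eps$, $N\lesssim\eps^2$. Then there is an $H^s$ solution $(A,w)$ on $[0,T^*]$, extended as a constant for $T>T^*$, such that along a subsequence \eqref{conv} holds with $T^\eps$ in place of $T_0$.
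\end{lemma}
{\bf Proof.} We extend functions of $T=\eps^2t$ as constants beyond $T^\eps$. We have $\psi=G_0^{-1}(v_3|_{z=\eta})+\OO(\eps^2)$ in $H^s$. With Lemma \ref{lin} this gives
\[
\|Z-Z_0\|_{s-1}+\|\UU-\WW Z\|_{s-1}+\|\tilde w\|_{s-1}\lesssim\eps^2 .
\]

\emph{The waves.} In \eqref{J} take $g=G^{-1}g_1$, where $g_1$ has mean zero and $\|g_1\|_{1/2}\le1$. Then $\HH g=\HH_0G_0^{-1}g_1+\OO(\eps)$ in $H^2$. Hence $\omega\mathcal J=\omega^{-1}J_{\tilde w}\psi+\OO(\eps^4)$ in $H^{-1}$, and the main term is $\OO(\eps^3)$. By \eqref{Zeq} and the definition of $\BB$,
\begin{equation}\label{nf1}
(\partial_t+i\omega)\big(Z+\BB(Z)\big)=\big(Q_3+(d\BB)Q_2\big)(Z)+\tfrac12\omega^{-1}J_{\tilde w}\,\omega^{-1}(Z-\bar Z)+\OO(\eps^4)
\end{equation}
in $H^{-5}$. So $A^\eps=\eps^{-1}e^{it\omega}Z$ is within $\OO(\eps)$ of a family which is uniformly Lipschitz in $T$ with values in $H^{-5}$. It is also within $\OO(\eps)$, in $H^{s-1}$, of a bounded family in $H^s$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $H^{s-1}$, uniformly in $T$, to some $A\in L^\infty H^s$.

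\emph{The vorticity.} We work in physical coordinates on a compact subset of $S$, which lies in the fluid for small $\eps$. The first two terms of the Neumann series are
\[
\Phi\circ\Theta=\HH_0(\psi-\eta G_0\psi)+\sigma\,\partial_z\HH_0\psi+\OO(\eps^3).
\]
Taylor's formula gives $\Phi=\HH_0(\psi-\eta G_0\psi)+\OO(\eps^3)$. This holds with all derivatives, since both functions are harmonic. Let $X=\nabla\HH_0G_0^{-1}\eta$. By \eqref{shape}, $G_0(\psi-\eta G_0\psi)=\partial_t\eta+\dv(\eta\nabla\psi)+\OO(\eps^3)$, so that
\[
v=\partial_tX+\tilde w+\nabla\HH_0G_0^{-1}\dv(\eta\nabla\psi)+\OO(\eps^3).
\]
From $\partial_t\Omega=-[v,\Omega]$ and the Jacobi identity we get
\begin{multline}\label{nf2}
\partial_t\big(\Omega+[X,\Omega]+\tfrac12[X,[X,\Omega]]\big)\\
=-\big[\tilde w+\tfrac12[X,\partial_tX]+\nabla\HH_0G_0^{-1}\dv(\eta\nabla\psi),\ \Omega\big]+\OO(\eps^3N).
\end{multline}
The right-hand side is $\OO(\eps^4)$. As before, a subsequence of $\eps^{-2}\Omega$ converges in $L^2_{\rm loc}$, uniformly in $T$. Composition with $\Theta$ changes it by $\OO(\eps)$. Because of the bound in $H^{s-1}(S)$, the convergence therefore holds in $H^{s-2}(S)$.

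By \eqref{norm},
\[
\int_{\mathcal D_t}\tilde w_h=-\int_{\T^2}\eta\nabla\psi=-\frac{\eps^2}2\im\int_{\T^2}\overline{A^\eps}\,\omega^{-1}\nabla A^\eps .
\]
The flat divergence of $\tilde w$ and the trace of $\tilde w_3$ are $\OO(\eps^3)$, and the flat curl is $\Omega+\OO(\eps^3)$. By \eqref{dc} and Lemma \ref{uniq} b), $\eps^{-2}\tilde w$ converges in $H^1$, uniformly in $T$, to some $w\in L^\infty H^s$ satisfying \eqref{con}.

\emph{The limit.} Insert $Z=\eps e^{-iT\omega/\eps^2}A^\eps$ into \eqref{nf1} and \eqref{nf2}. Approximate $A$ by finitely many modes and use the Riemann--Lebesgue lemma. Then each multilinear term converges weakly in $T$ to its mean over the fast time. Thus \eqref{nf1} yields \eqref{amp}.

For \eqref{nf2} we use $X=\re\nabla\HH_0\omega^{-2}Z$ and $\partial_tX=\im\nabla\HH_0\omega^{-1}Z+\OO(\eps^2)$. We find
\[
\frac1{2\eps^2}[X,\partial_tX]\rightharpoonup v^S,\qquad\frac1{\eps^2}\,\eta\nabla\psi\rightharpoonup\sum_r\frac1{2\omega_r}\im\big(\overline{P_rA}\,\nabla P_rA\big).
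\]
The last field is divergence-free, because $\Delta P_rA=-r^2P_rA$. Since $\eps^{-2}\Omega$ converges strongly, we obtain $\partial_T\curl w=-[w+v^S,\curl w]$, which is \eqref{CL}.\qed

\section{The Energy Estimates}\label{sec3}

We need a simple commutator calculus. For an operator $K$ on $\T^2$ write $Ke^{i\xi\cdot x}=\sum_kK(k,\xi)e^{i(\xi+k)\cdot x}$. For $|\mu|\le1$ let $\PP^\mu$ be the space of operators with finite norm
\[
|K|_\mu=\sup_{k,\xi,j}\ \la k\ra^{10}\Big(\la\xi\ra^{-\mu}|K(k,\xi)|+\la\xi\ra^{1-\mu}|K(k,\xi+e_j)-K(k,\xi)|\Big).
\]
The entries may be matrices. We have $\omega\in\PP^{1/2}$. For $f\in H^{10}$ we have $f\in\PP^0$ and $f\partial_j\in\PP^1$.

\begin{lemma}\label{calc}
Let $K\in\PP^\mu$, $K'\in\PP^{\mu'}$ and $|\tau|\le4$.\\[1mm]
{\bf a)} $K:H^{\tau+\mu}\to H^\tau$ has norm $\OO(|K|_\mu)$.\\[1mm]
{\bf b)} If $K$ is scalar, then $[K,K']:H^{\tau+\mu+\mu'-1}\to H^\tau$ has norm $\OO(|K|_\mu|K'|_{\mu'})$.\\[1mm]
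{\bf c)} The map $\eta\mapsto G(\eta)$ is analytic from a neighborhood of $0$ in $H^{15}$ into $\PP^1$.
\end{lemma}
{\bf Proof.} Part a) follows from $\la\xi+k\ra^\tau\lesssim\la\xi\ra^\tau\la k\ra^4$ and Young's inequality. The entries of $[K,K']$ are sums, over $k$ and $l$ with fixed $k+l$, of
\[
\big(K(k,\xi+l)-K(k,\xi)\big)K'(l,\xi)-\big(K'(l,\xi+k)-K'(l,\xi)\big)K(k,\xi).
\]
Summing differences along a lattice path bounds this by a multiple of $\la k\ra^{-7}\la l\ra^{-7}\la\xi\ra^{\mu+\mu'-1}$. This gives b).

For c), the Neumann series shows that $G(\eta):H^{3/2}\to H^{1/2}$ is analytic in $\eta\in H^3$. Let $e=e^{ix_j}$ and $f\in H^{3/2}$. The function $\HH(ef)-e\HH f$ has zero boundary data and Laplacian $-2\nabla e\cdot\nabla\HH f+e\HH f\in H^1$, so it lies in $H^3$. Hence $K_j(\eta)=e^{-1}[G(\eta),e]:H^{3/2}\to H^{3/2}$ is also analytic in $\eta\in H^3$. Its entries are $G(k,\xi+e_j)-G(k,\xi)$.

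By translation invariance, $[\partial_i,K(\eta)]=dK(\eta)[\partial_i\eta]$ for $K=G$ and for $K=K_j$. So commutators with up to twelve derivatives have the same mapping properties, analytically in $\eta\in H^{15}$. Each commutator multiplies the entries by $ik_i$, and c) follows.\qed

\medskip
Now we turn to the equations on the surface. Let $\ell=s-2$ and
\begin{gather*}
a=-\partial_zp|_{z=\eta},\qquad b=(\partial_1p,\partial_2p)|_{z=\eta}=a\nabla\eta,\qquad\theta=D_tb,\\
\zeta=(G\partial_j^\ell b)_{j=1,2},\qquad\varphi=(\partial_j^\ell\theta)_{j=1,2},\qquad u=\zeta+i\omega\varphi .
\end{gather*}
The function $u$ has mean zero and takes values in $\mathbb C^4$. Let $\Gamma=(\partial_j^\ell\partial_iG_0)_{i,j=1,2}$. It is elliptic of order $s$ and has the left inverse $\Gamma^\dagger=(\Gamma^*\Gamma)^{-1}\Gamma^*$ on functions with mean zero.

\begin{lemma}\label{surf}
Along smooth solutions of \eqref{euler}, the quantities above are functions of $\UU$ with the following properties.\\[1mm]
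{\bf a)} $a-1\in\TT_1^{s-1}$, $\ D_ta\in\TT_1^{s-3/2}$, $\ b-\nabla\eta\in\TT_2^{s-1}$, $\ \theta-\nabla(v_3|_{z=\eta})\in\TT_2^{s-3/2}$, and $u-\Gamma Z_0\in\TT_2^0$.\\[1mm]
{\bf b)} There are $R_1\in\TT_2^0$ and $R_2\in\TT_2^{1/2}$ such that
\begin{equation}\label{sys}
D_t\zeta=G\varphi+R_1,\qquad D_t\varphi=-a\zeta+R_2 .
\end{equation}
\end{lemma}
{\bf Proof.} Inside the fluid all derivatives are physical, and $\partial_3=\partial_z$. We use
\begin{gather*}
[D_t,\partial_i]=-\partial_iv\cdot\nabla,\qquad D_t\partial_iv=-\nabla\partial_ip-\partial_iv\cdot\nabla v,\\
\Delta D_tf=D_t\Delta f+\Delta v\cdot\nabla f+2\nabla v:\nabla^2f .
\end{gather*}
The functions $p$, $p_1=D_tp$ and $p_2=D_tp_1$ vanish on the surface. We have $\Delta p=-\tr(\nabla v)^2$, and $\partial_3p=-1$ at the bottom. Hence $p+z\in\TT_1^{s+1/2}$. Near the bottom $\sigma$ vanishes, and a cut-off improves this to $\TT_1^{s+1}$ there. Next,
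\[
\Delta p_1=\Delta v\cdot\nabla p+4\nabla v:\nabla^2p+2\tr(\nabla v)^3,\qquad\partial_3p_1=\partial_3v\cdot\nabla p\ \text{ at the bottom}.
\]
Thus $p_1\in\TT_1^s$ and $L_i:=D_t\partial_ip=\partial_ip_1-\partial_iv\cdot\nabla p\in\TT_1^{s-1}$. On the surface, $D_ta=-L_3$ and $\theta_i=L_i=-\partial_i\eta\,\partial_3p_1+a\,n\cdot\partial_iv$. Together with Lemma \ref{calc} this proves a).

The quantities $D_t\nabla v$ and $D_t\partial_i\partial_jp=\partial_iL_j-\partial_iv\cdot\nabla\partial_jp$ lie in $\TT_1^{s-2}$. So does $D_t\Delta v$, because $\Delta D_tv=\nabla\tr(\nabla v)^2$. Therefore $D_t\Delta p_1$ and $\Delta p_2$ lie in $\TT_1^{s-2}$. At the bottom,
\[
\partial_3p_2=(D_t\partial_3v)\cdot\nabla p+\partial_3v\cdot(L+\nabla p_1)\in\TT_1^{s-3/2}
\]
by the improved regularity of $p$. We conclude that $p_2\in\TT_1^s$.

For $i=1,2$ the function $\pi_i=\partial_ip-\HH b_i$ has zero boundary data, and its Laplacian lies in $\TT_2^{s-2}$. So $\pi_i\in\TT_2^s$. A direct computation gives
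\[
D_tL_i=\partial_ip_2+\nabla p\cdot\nabla\partial_ip-2\partial_iv\cdot L .
\]
On the surface $\nabla p=-an$ and $\partial_ip_2=-\partial_i\eta\,\partial_3p_2$. Hence
\[
D_t\theta+aGb=F,\qquad F_i=-\partial_i\eta\,\partial_3p_2-a\,n\cdot\nabla\pi_i-2\partial_iv\cdot L\in\TT_2^{s-3/2}.
\]
With $\partial=\partial_j$ this yields \eqref{sys}, where
\begin{align*}
R_1&=[D_t,G]\partial^\ell b-G\big([\partial^\ell,V]\cdot\nabla b\big),\\
R_2&=\partial^\ell F-[\partial^\ell,V]\cdot\nabla\theta-[\partial^\ell,a]Gb-a\sum_{i=0}^{\ell-1}\partial^i\,dG(\eta)[\partial\eta]\,\partial^{\ell-1-i}b .
\end{align*}
By Lemma \ref{calc}, the operator $[D_t,G]=dG(\eta)[v\cdot n]+[V\cdot\nabla,G]$ maps $H^{\tau+1}$ to $H^\tau$ for $|\tau|\le4$. It is analytic in $\UU\in\mathbb H^{s-1}$ and vanishes at $\UU=0$. In the last sum we use that $dG(\eta)[\partial\eta]$ maps $H^{i+2}$ to $H^{i+1}$, uniformly in $\lambda$. For $i\ge1$ this follows from the Neumann series with $s-1$ in place of $s$, and for $i=0$ from Lemma \ref{calc}. The other terms are covered by the standard estimate
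\begin{equation}\label{kp}
\|[\mu(D),f]g\|_\tau\lesssim\|f\|_{r+\tau}\|g\|_5+\|f\|_5\|g\|_{r+\tau-1},\qquad\tau\ge-1,
\end{equation}
for multipliers $\mu(D)$ with a classical symbol of order $r\ge0$.\qed

\medskip
For admissible states, Lemmas \ref{lin} and \ref{surf} a) imply
\begin{equation}\label{rec}
\|\UU-\WW\Gamma^\dagger u\|_{s-1}\lesssim d,\qquad\|\UU-\WW\Gamma^\dagger u\|_s\lesssim d^*,\qquad M\lesssim\|u\|_0+N .
\end{equation}
Moreover $\|u\|_{-1}\lesssim m$ and $\|u\|_0\lesssim M$. We put $a'=a-1$ and $G'=G-G_0$, so that $|a'|_0+|G'|_1\lesssim m$. The basic energy is
\[
E=\tfrac12\la a\zeta,\zeta\ra+\tfrac12\la G\varphi,\varphi\ra=\big(\tfrac12+\OO(m)\big)\|u\|_0^2 .
\]
For a time-dependent operator $K$ we have
\begin{equation}\label{leib}
\partial_t\la Kf,f\ra=\big\la([D_t,K]+(\dv V)K)f,f\big\ra+\big\la(K+K^*)f,D_tf\big\ra .
\end{equation}
So \eqref{sys} gives $\partial_tE=\FF(\UU)$ with
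\[
\FF=\tfrac12\la(D_ta+a\dv V)\zeta,\zeta\ra+\tfrac12\la([D_t,G]+(\dv V)G)\varphi,\varphi\ra+\la a\zeta,R_1\ra+\la G\varphi,R_2\ra .
\]
By \eqref{tame}, $\FF=\FF_3+\OO(m^2M^2)$ with a cubic form $\FF_3$. The associated trilinear form is bounded by a sum of products of one $\mathbb H^{s-1}$ norm and two $\mathbb H^s$ norms. Therefore \eqref{rec} gives
\begin{equation}\label{dE}
\partial_tE=\mathcal N(u)+\OO(dM^2+mMN),\qquad\mathcal N(u):=\FF_3(\WW\Gamma^\dagger u).
\end{equation}
The form $\mathcal N$ is translation invariant and bounded on $L^2$. With $u^+=u$ and $u^-=\bar u$ we write
\[
\mathcal N(u)=\sum_{\iota\in\{\pm\}^3}\ \sum_{\xi_1+\xi_2+\xi_3=0}c_\iota(\xi_1,\xi_2,\xi_3)\big[\widehat{u^{\iota_1}}(\xi_1),\widehat{u^{\iota_2}}(\xi_2),\widehat{u^{\iota_3}}(\xi_3)\big].
\]
Here all $\xi_j\ne0$. The $c_\iota$ are uniformly bounded trilinear forms on $\mathbb C^4$, chosen symmetric under permutations of the three slots.

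\begin{lemma}\label{symb}
Let $c(\xi,k)=c_\iota(\xi,-\xi-k,k)$. Then
\begin{align*}
|c(\xi,k)|&\lesssim|k|^{3/2-s}&&\text{if }|k|\le\min(|\xi|,|\xi+k|),\\
|c(\xi+e_j,k)-c(\xi,k)|&\lesssim|k|^{5/2-s}|\xi|^{-1}&&\text{if }8|k|\le|\xi| .
\end{align*}
\end{lemma}
{\bf Proof.} Let $Z=\eta+i\omega\psi$ be smooth with mean zero. The potential flow with surface $\tau\eta$ and surface potential $\tau\psi$ has the state $\tau\WW Z+\OO(\tau^2)$. The identity $\partial_tE=\FF(\UU)$ does not use \eqref{norm}. Hence $\FF_3(\WW Z)$ is the cubic part of $\partial_tE$ along \eqref{zcs} with $\mathcal J=0$.

For such flows $V=\nabla\psi-W\nabla\eta$ and $a=1+D_tW$. We eliminate all time derivatives and expand $G$ by means of \eqref{zcs} and \eqref{shape}. Then $\FF_3(\WW Z)$ becomes a finite sum of integrals of trilinear expressions in $\eta$ and $\psi$, built from products, derivatives and $G_0$.

Give $\eta$, $\psi$, $\partial_t$ the weights $-1$, $-\frac32$, $\frac12$, and give $\partial_j$, $G$, $G_0$ the weight $1$. All formulas just used are homogeneous, and the integrand of $\partial_tE$ has weight $2s-\frac32$. So, in terms of $Z$, each term has total order $2s+\frac32$. In a trilinear integral every multiplier acts at one of the frequencies $\pm\xi_j$ or at $0$. Now substitute $Z=\Gamma^\dagger u$. Each entry of $c_\iota$ is then a finite sum of products $q_1(\xi_1)q_2(\xi_2)q_3(\xi_3)$. Each $q_j$ is a power of $\tanh(h|\xi_j|)$ times a smooth homogeneous function on $\R^2\setminus\{0\}$. The three degrees lie in $\frac12\mathbb Z$ and add up to $\gamma=\frac32-s$. This proves the first estimate for $|\xi|\le4|k|$.

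Let $|\xi|\ge4|k|$. Replacing the hyperbolic tangents in $q_1$ and $q_2$ by $1$ causes an error which is exponentially small in $|\xi|$. Taylor expansion of $q_2(-\xi-k)$ in $k$ then gives a finite sum
\[
c(\xi,k)=\sum_{\kappa\ge-1/2}c^\kappa(\xi,k)+\OO(|\xi|^{-1}|k|^{\gamma+1}).
\]
Here $c^\kappa$ is homogeneous of degree $\kappa\in\frac12\mathbb Z$ in $\xi$, and $|c^\kappa|+|\xi||\nabla_\xi c^\kappa|\lesssim|\xi|^\kappa|k|^{\gamma-\kappa}$. Fix $k$ and let $\xi\to\infty$ along a lattice ray. Since $c$ is bounded, all $c^\kappa$ with $\kappa>0$ vanish on this ray. By density they vanish identically, and both estimates follow.\qed

\medskip
Let $\Psi_\iota=\sum_j\iota_j\omega(\xi_j)$. We define $E_3(u)$ as the real part of the sum for $\mathcal N(u)$ with $c_\iota$ replaced by $c_\iota/(i\Psi_\iota)$. This is possible by \eqref{nonres}. The derivative of $E_3$ along $\partial_tu=-i\omega u$ is $-\mathcal N(u)$.

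By symmetry we may assume in this sum that $k=\xi_3$ is a shortest frequency. This introduces a bounded weight, which is constant for $|\xi_1|\ge4|k|$. Write $\xi=\xi_1$. If $\iota_1\ne\iota_2$, then $|\nabla_\xi\Psi_\iota|\lesssim|k||\xi|^{-3/2}$ for $|\xi|\ge4|k|$. If $\iota_1=\iota_2$, then $|\Psi_\iota|\gtrsim|\xi|^{1/2}$ and $|\nabla_\xi\Psi_\iota|\lesssim|\xi|^{-1/2}$. We now use Lemma \ref{symb}, estimating differences by the sum of absolute values when $|\xi|\le8|k|$. This yields
\begin{equation}\label{E3}
E_3=\la Bu,u\ra+\la B'u,\bar u\ra,\qquad|B|_0+|B^*|_0+|B'|_{-1/2}\lesssim\|u\|_{-2},
\end{equation}
where $B$ and $B'$ depend real-linearly on $u$ through the third slot. Indeed, the entries and their differences decay like $|k|^{9/2-s}$, and passing to the adjoint costs at most one power of $|k|$.

We replace $B$ by its self-adjoint part and write $B=B_e+iB_o$, with $B_e$ real symmetric and $B_o$ real antisymmetric. Both belong to $\PP^0$ with the same bound. The modified surface energy is
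\[
\EE_1=E+E_3+E_4,\qquad E_4=\la B_ea'\zeta,\zeta\ra+\la B_eG'\varphi,\varphi\ra .
\]

\begin{lemma}\label{en1}
For solutions with admissible data, $\EE_1=(\frac12+\OO(m))\|u\|_0^2$ and
\[
|\partial_t\EE_1|\lesssim(m^2+\nu)M^2+mMN .
\]
\end{lemma}
{\bf Proof.} The first claim follows from \eqref{E3}. In this proof $\equiv$ means equality up to $\OO(m^2M^2)$. By \eqref{sys},
\[
\partial_tu=-i\omega u-V\cdot\nabla u+y+\rho,\qquad y=G'\varphi-i\omega(a'\zeta),
\]
where $\rho=R_1+i\omega R_2-i[\omega,V\cdot\nabla]\varphi$. We have $\|\rho\|_0+\|y\|_{-1/2}\lesssim mM$ and $\|\partial_tu+i\omega u\|_{-2}\lesssim m^2$.

Consider the contributions of the nonlinear terms to $\partial_tE_3$. Those in the third slot are $\equiv0$ by \eqref{E3}, and so are those of $\rho$. After an integration by parts, the transport term produces $[B,V\cdot\nabla]$, $[B',V\cdot\nabla]$ and $\dv V$, so its contribution is $\equiv0$ by Lemma \ref{calc}. Since $B'$ gains half a derivative, the terms containing both $B'$ and $y$ are $\equiv0$. Thus
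\[
\partial_tE_3+\mathcal N(u)\equiv2\la Bu,y\ra=2\la B_e\zeta-B_o\omega\varphi,G'\varphi\ra-2\la B_o\zeta+B_e\omega\varphi,\omega(a'\zeta)\ra .
\]
The terms containing $B_o$ equal
\[
-\la(G'B_o\omega-\omega B_oG')\varphi,\varphi\ra-\la(a'\omega B_o-B_o\omega a')\zeta,\zeta\ra .
\]
Each operator here is the difference of two orderings of the same three factors. By Lemma \ref{calc} b) they have orders $\frac12$ and $-\frac12$ and norms $\OO(m^2)$, so these terms are $\equiv0$. Reordering the factors in the other terms gives
\begin{equation}\label{bad}
\partial_tE_3+\mathcal N(u)\equiv2\la B_e\zeta,(G'-a'G_0)\varphi\ra .
\end{equation}
The right-hand side still loses half a derivative, and $E_4$ is chosen to cancel it.

The operators $D_ta$ and $[D_t,B_e]=\partial_tB_e+[V\cdot\nabla,B_e]$ have order $0$ and norm $\OO(m)$. The operator $[D_t,G']$ has order $1$ and norm $\OO(m)$. So \eqref{leib}, \eqref{sys} and Lemma \ref{calc} b) give
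\begin{align*}
\partial_tE_4&\equiv\la(B_ea'+a'B_e)\zeta,G\varphi\ra-\la(B_eG'+G'B_e)\varphi,a\zeta\ra\\
&\equiv2\la B_e\zeta,(a'G-aG')\varphi\ra .
\end{align*}
Since $G'-a'G_0+a'G-aG'=0$, this cancels \eqref{bad}. The claim now follows from \eqref{dE}.\qed

\medskip
It remains to control the vorticity. From now on spatial derivatives are flat, and $\nabla^\sigma$ denotes the physical gradient. On $S$ we have $D_t\Omega=\Omega\cdot\nabla^\sigma v$ and $D_t=\partial_t+U\cdot\nabla$, where
\[
U=\Big(v_h,\ \frac{v_3-\chi e^{z|D|}(v\cdot n)-v_h\cdot\nabla_x\sigma}{1+\partial_z\sigma}\Big)\in\TT_1^{s-1/2}.
\]
The field $U$ is tangent to $\partial S$ and equals $(V,0)$ on top. Its linear part is $\Lambda v=v-e_3\,\chi e^{z|D|}(v_3|_{z=0})$. To keep the full regularity we now define the displacement of the waves through $b$:
\[
X=\mathcal Xb,\qquad Y=\Lambda X,\qquad\mathcal X=\nabla\HH_0G_0^{-1}\Delta^{-1}\dv:\ H^r(\T^2)\to H^{r+3/2}(S).
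\]

\begin{lemma}\label{disp}
The fields $\nabla X$ and $Y$ are $\OO(m)$ in $H^{s-2}$ and $\OO(M)$ in $H^{s-1}$. For solutions with admissible data, $D_t\nabla X-\nabla^\sigma v$ and $D_tY-U$ are $\OO(d)$ in $H^{s-2}$ and $\OO(d^*)$ in $H^{s-1}$.
\end{lemma}
{\bf Proof.} The first claim holds because $X,Y\in\TT_1^{s+1/2}$. By Lemmas \ref{lin} and \ref{surf} a), $\mathcal X\theta-v$ is $\OO(d)$ in $H^{s-1}$ and $\OO(d^*)$ in $H^s$. By \eqref{tame} we may discard terms in $\TT_2^{s-1}$. The claim for $Y$ then follows from
\[
D_tY=\Lambda\mathcal X\theta-\Lambda\mathcal X(V\cdot\nabla b)+U\cdot\nabla Y .
\]
Each entry of $\nabla\mathcal X$ has the form $\HH_*\mu(D)$. Here $\mu$ has order $0$, and $\HH_*$ is the flat harmonic extension with a homogeneous Dirichlet or Neumann condition at the bottom. With $g=\mu(D)b$ we have
\[
D_t\HH_*g=\HH_*\mu(D)\theta+\HH_*[V\cdot\nabla,\mu(D)]b+f,\qquad f=U\cdot\nabla\HH_*g-\HH_*(V\cdot\nabla g).
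\]
The second term lies in $\TT_2^{s-1}$ by \eqref{kp}. The function $f$ vanishes on top, and
\[
\Delta f=\Delta U\cdot\nabla\HH_*g+2\nabla U:\nabla^2\HH_*g\in\TT_2^{s-3}.
\]
At the bottom, $f=0$ in the Dirichlet case, and $\partial_zf=\partial_zU\cdot\nabla\HH_*g\in\TT_2^{s-5/2}$ in the Neumann case. Hence $f\in\TT_2^{s-1}$. Since also $\nabla v-\nabla^\sigma v\in\TT_2^{s-1}$, the proof is complete.\qed

\medskip
Let $\Xi=\Omega-\Omega\cdot\nabla X$ and
\[
\mathcal Q(Y,f,g)=\sum_{|\alpha|\le s-1}\int_S\big((\dv Y)\,\partial^\alpha f-2[\partial^\alpha,Y\cdot\nabla]f\big)\cdot\partial^\alpha g .
\]
With the norm $\|f\|_{s-1}^2=\sum_{|\alpha|\le s-1}\|\partial^\alpha f\|_0^2$, the modified energy of the vorticity is
\[
\EE_2=\|\Xi\|_{s-1}^2-\mathcal Q(Y,\Xi,\Xi).
\]

\begin{lemma}\label{en2}
For solutions with admissible data, $\EE_2=(1+\OO(M))N^2$ and
\[
|\partial_t\EE_2|\lesssim(m^2+\nu)N^2+\nu^2M^2 .
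\]
\end{lemma}
{\bf Proof.} Leibniz's rule and Sobolev's embedding give
\begin{equation}\label{Q}
|\mathcal Q(Y,f,g)|\lesssim\big(\|Y\|_{s-2}\|f\|_{s-1}+\|Y\|_{s-1}\|f\|_{s-2}\big)\|g\|_{s-1}.
\end{equation}
Since $\|\Xi\|_{s-2}\lesssim\nu$ and $\|\Xi\|_{s-1}=(1+\OO(M))N$, the first claim follows. Next,
\[
D_t\Xi=\Omega\cdot(\nabla^\sigma v-D_t\nabla X)-(\Omega\cdot\nabla^\sigma v)\cdot\nabla X .
\]
By Lemma \ref{disp}, $\|D_t\Xi\|_{s-1}\lesssim dN+d^*\nu$. As $U$ is tangent to $\partial S$,
\[
\partial_t\|\Xi\|_{s-1}^2=\mathcal Q(U,\Xi,\Xi)+\OO\big((dN+d^*\nu)N\big).
\]

The form $\mathcal Q(Y,\Xi,\Xi)$ is a sum of integrals of three factors. Each factor carries at most $s-1$ derivatives, and there are at most $2s-1$ in total. We differentiate using $\partial_t\int_Sf=\int_S(D_tf+f\dv U)$ and $D_t\partial^\beta=\partial^\beta D_t-[\partial^\beta,U\cdot\nabla]$. This gives
\[
\partial_t\mathcal Q(Y,\Xi,\Xi)=\mathcal Q(D_tY,\Xi,\Xi)+\mathcal Q(Y,D_t\Xi,\Xi)+\mathcal Q(Y,\Xi,D_t\Xi)+I .
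\]
By \eqref{Q} and Lemma \ref{disp}, the first three terms add up to $\mathcal Q(U,\Xi,\Xi)+\OO((dN+d^*\nu)N)$. The term $I$ is a sum of integrals of products of derivatives of $U$, $Y$, $\Xi$, $\Xi$. Each factor carries at most $s-1$ derivatives, and there are at most $2s$ in total. The two factors with the fewest derivatives carry at most $2s/3\le s-4$ each. We bound them in $L^\infty$ by the $H^{s-2}$ norms, and the other two in $L^2$. Hence $|I|\lesssim m^2N^2+\nu^2M^2$. Finally, $d^*\nu N\le m^2N^2+\nu^2M^2+\nu N^2$.\qed

\medskip
As long as $M\le\eps_1$, we have $a\ge\frac12$ and $h+\eta\ge h/2$. So the continuation criterion quoted in the introduction applies, and the solution remains smooth.

\medskip
{\bf Proof of Theorem \ref{life}.} Suppose that $M\le K\eps\le\eps_1$ and $N\le K\delta$ on $[0,t]$, with $K\ge1$. Lemmas \ref{en1} and \ref{en2} give
\[
\eps^{-2}\EE_1(t)+\delta^{-2}\EE_2(t)\lesssim1+K^4(\eps^2+\delta)t .
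\]
Let $t\le K^{-4}/(\eps^2+\delta)$. By \eqref{rec} and $\delta\le\eps$ we get $M\le C\eps$ and $N\le C\delta$, with $C\ge1$ independent of $K$. Taking $K=2C$, the theorem follows by continuity.\qed

\medskip
{\bf Proof of Theorem \ref{main}.} Choose $K$ such that
\[
\|\WW e^{-i\tau\omega}A(T)\|_{s-1}+\|\curl w(T)\|_{s-2}\le K-1\qquad\text{for all }\tau\in\R,\ T\in[0,T_0].
\]
Let $T^\eps\le T_0$ be maximal such that the solution exists on $[0,T^\eps/\eps^2]$ and satisfies there
\begin{equation}\label{boot}
m\le K\eps,\qquad\nu\le K\eps^2,\qquad M\le\eps_1 .
\end{equation}
By interpolation these inequalities are strict at $t=0$ for small $\eps$. Let $\EE=\eps^{-2}\EE_1+\eps^{-4}\EE_2$. By \eqref{rec} it is equivalent to $\eps^{-2}M^2+\eps^{-4}N^2$. Lemmas \ref{en1} and \ref{en2} and \eqref{boot} yield
\[
\partial_t\EE\lesssim K^2\eps^2\,\EE .
\]
Since $\EE(0)=\OO(1)$, Gronwall's inequality gives $M\lesssim\eps$ and $N\lesssim\eps^2$ on $[0,T^\eps/\eps^2]$.

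Lemma \ref{comp} therefore applies to every sequence $\eps\to0$ along which $T^\eps$ converges, say to $T^*$. By Lemma \ref{uniq} c), the limit agrees with the given solution $(A,w)$ on $[0,T^*]$. That solution is continuous in $H^{s-1}$, so \eqref{conv} holds with $T^\eps$ in place of $T_0$. For small $\eps$ the inequalities \eqref{boot} are then strict at $t=T^\eps/\eps^2$. This forces $T^\eps=T_0$ and proves \eqref{conv}.

Finally, let initial values be given. Approximate them in $H^s$ by smooth $A_0^\eps$ with mean zero and by smooth divergence-free $w_0^\eps$ tangent to $\partial S$, in such a way that $\eps\|A_0^\eps\|_{s+2}^2\to0$. Put
\[
\eta=\eps\re A_0^\eps,\qquad v=\eps\nabla^\sigma\HH\omega^{-1}\im A_0^\eps+\eps^2\,\frac{(D\Theta)\,w_0^\eps}{\det D\Theta}+c^\eps .
\]
The middle term is a Piola transform, so it is divergence-free in $\mathcal D_0$ and tangent to the boundary. The horizontal constant $c^\eps=\OO(\eps^2)$ is chosen so that \eqref{norm} holds. These data satisfy the hypotheses of the theorem. Theorem \ref{life} and Lemma \ref{comp} produce an $H^s$ solution with the prescribed initial values on some interval $[0,T_0]$. It is unique by Lemma \ref{uniq} c).\qed

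\begin{remark}\label{sharp}{\rm
Let $A=\alpha(T)e^{ix_1}$ with $|\alpha(0)|=1$, and let $w$ be independent of $x_1$. Then $J_w$ preserves the first component of the wave vector. So \eqref{amp} preserves this form of $A$ and only rotates the phase of $\alpha$. Formula \eqref{drift} gives the classical drift
\[
v^S=(u_S(z),0,0),\qquad u_S(z)=\frac{\omega_1\cosh(2(z+h))}{2\sinh^2h}.
\]
Thus the inviscid model for Langmuir rolls with a prescribed Stokes drift is a special case of Theorem \ref{main}.

In particular, the constant $w$ determined by \eqref{con} gives a solution for all $T$. Take the corresponding irrotational data and add $\delta=\eps^3$ times the Piola transform of $(\cos x_2,0,0)$. Theorem \ref{main} applies for every $T_0$, and Lemma \ref{en2} gives $N\lesssim\delta$ with a constant depending on $T_0$. Equation \eqref{nf2} is linear in $\Omega$, so the proof of Lemma \ref{comp} shows that $\Omega/\delta$ converges to the solution of $\partial_Tf+[w+v^S,f]=0$ with $f(0)=(0,0,\sin x_2)$. This solution is
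\[
f=\big(T\,u_S'(z)\sin x_2,\ 0,\ \sin x_2\big).
\]
The waves tilt vertical vorticity into streamwise vorticity, which grows linearly in $T$. Hence the bound $\|\Omega\|_{s-1}\le C\delta$ of Theorem \ref{life} fails on every time scale much longer than $\eps^{-2}$.}
\end{remark}

\end{document}
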